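\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\fix}{\operatorname{fix}}

\title{Tight Bounds for Induced Regular Subgraphs\\ and the Erd\H{o}s--Szemer\'edi Sunflower Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A problem of Szemer\'edi, recorded by Erd\H{o}s in 1975, asks how many edges force an induced $k$-regular subgraph in an $n$-vertex graph. Janzer and Sudakov settled the non-induced version, which is the Erd\H{o}s--Sauer problem. We settle the induced version: for every fixed $k\ge3$, the answer is
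\[
        \Theta_k(n\log\log n).
\]
The main ingredient is a proof of the Erd\H{o}s--Szemer\'edi sunflower conjecture for every number of petals: a family of subsets of an $N$-element set with no $k$-petal sunflower has at most $(2-c_k)^N$ members, where $c_k>0$ and $N$ is large. Naslund and Sawin had proved this for three petals. The proof combines a dimension count with an $\ell^2$ estimate for a tensor that detects sunflowers.
\end{abstract}

\section{Introduction}

A basic aim of extremal graph theory is to determine which structures appear once a graph has slightly more edges than a forest. An $n$-vertex graph with $n$ edges contains a cycle, and a shortest cycle is an induced $2$-regular subgraph. Two natural ways to strengthen this fact are to ask for several interlocking cycles and to ask for a regular subgraph of higher degree.

In 1975, Erd\H{o}s raised questions of both kinds \cite{ErdosAberdeen,Erdos1975}. Among those of the first kind is the problem of nested cycles without geometric crossings. Gil Fern\'andez, Kim, Kim and Liu \cite{GKKL} showed that constant average degree forces two such cycles, and Xu, Zeng and Zhang \cite{XZZ} showed that polylogarithmic average degree forces any fixed number. Dragani\'c \cite{Draganic} lowered the degree to $2^{O(\log^*n)}$, and Ai, Gutin and Hao \cite{AGH} proved that a constant suffices.

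The main question of the second kind is the Erd\H{o}s--Sauer problem, which asks how many edges force a $k$-regular subgraph for fixed $k\ge3$. Pyber \cite{Pyber} proved the upper bound $O_k(n\log n)$, using the algebraic method of Alon, Friedland and Kalai \cite{AFK}. Pyber, R\"odl and Szemer\'edi \cite{PRS} gave a construction with $\Omega(n\log\log n)$ edges, and Janzer and Sudakov \cite{JS} proved the matching upper bound.

These upper bounds are obtained by deleting edges, so the regular subgraphs they produce need not be induced. Along with the Erd\H{o}s--Sauer problem, Erd\H{o}s \cite{Erdos1975} recorded the following question of Szemer\'edi.

\begin{problem}\label{prob:induced}
For fixed $k\ge3$, how many edges force an induced $k$-regular subgraph in an $n$-vertex graph?
\end{problem}

Erd\H{o}s observed that $O(n^{5/3})$ edges suffice for $k=3$, since they force either $K_4$ or an induced $K_{3,3}$. We are not aware of a published upper bound of the form $n^{1+o(1)}$ for any $k\ge3$. Our main result determines the order of magnitude for all $k$. Let $F_k(n)$ be the least integer such that every $n$-vertex graph with at least $F_k(n)$ edges has a non-empty induced $k$-regular subgraph.

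\begin{theorem}\label{thm:main}
For each fixed integer $k\ge3$, there are constants $c,C_k>0$ and $n_k$ such that, for every $n\ge n_k$,
\[
        c\,n\log\log n\le F_k(n)\le C_k\,n\log\log n.
\]
\end{theorem}

The lower bound is the construction of \cite{PRS}. The upper bound follows from the theorem of Janzer and Sudakov together with the next statement, in which the number of vertices plays no role.

\begin{theorem}\label{thm:regular}
For each integer $k\ge3$, there is $r_k$ such that every graph with an $r$-regular subgraph for some $r\ge r_k$ has an induced $k$-regular subgraph.
\end{theorem}

To obtain a constant $r_k$ we have to solve a problem in extremal set theory. A \emph{$k$-sunflower} is a collection of $k$ distinct sets whose pairwise intersections are all the same. Erd\H{o}s and Szemer\'edi \cite{ES} conjectured in 1978 that a family of subsets of an $N$-element set with no $k$-sunflower has size exponentially smaller than $2^N$. Naslund and Sawin \cite{NS} proved this for $k=3$, by the polynomial method of Croot, Lev and Pach \cite{CLP} and Ellenberg and Gijswijt \cite{EG}. For $k\ge4$, the best bound known to us is $2^{N(1-\Omega_k(1/\log N))}$, due to Alweiss, Lovett, Wu and Zhang \cite{ALWZ}. We prove the conjecture for all $k$.

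\begin{theorem}\label{thm:sunflower}
For each integer $k\ge3$, there are constants $c_k>0$ and $N_k$ such that, for every $N\ge N_k$, every family of subsets of an $N$-element set with no $k$-sunflower has at most $(2-c_k)^N$ members.
\end{theorem}

We outline the arguments, beginning with sunflowers. We work with vectors in $[q]^m$. A signed sum over the permutations of $[k]$ gives a tensor that is supported on the $k$-tuples whose entries are all equal or all distinct. Its $m$th tensor power is diagonal on a sunflower-free family. For $k=3$ such a tensor has small slice rank, but for $k\ge4$ this argument is blocked by the terms in which no variable is free.

We bound these terms in norm instead. If the family is large, a dimension count gives a function on it that is concentrated almost entirely at one point and yet annihilates every term with many free variables. The terms with no free variable correspond to derangements, and the signs of the derangements of $[k]$ sum to $\pm(k-1)$. This imbalance makes the norm of the surviving terms exponentially smaller than the diagonal entries, which is a contradiction.

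For Theorem~\ref{thm:regular}, we pass to an induced subgraph that is nearly regular and has girth at least five. In it we find independent sets $A$ and $B$ such that every vertex of $A$ has exactly $k$ neighbours in $B$. These neighbourhoods form a nearly regular hypergraph on $B$, in which many matchings cover the same vertex set. A sunflower among those matchings gives a $k$-regular subhypergraph, and hence an induced $k$-regular subgraph.

Several of these ideas come from earlier work. To our knowledge, the use of sunflowers of matchings to find regular subhypergraphs is due to Janzer, Sudakov and Tomon \cite{JST}. With the bound of \cite{ALWZ}, this approach needs degrees that grow with the number of vertices, whereas constant degree suffices in Lemma~\ref{lem:matchings} below. Detecting distinct entries by a signed sum over permutations is a device used by Naslund \cite{Naslund}. The passage between set systems and $[q]^m$ was studied by Alon, Shpilka and Umans \cite{ASU}. The removal of short cycles from a $K_{s,s}$-free graph by vertex sampling is standard; see \cite{KLST,DGHMS}. We include proofs of all these steps in the forms we need.

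Finally, Theorem~\ref{thm:sunflower} should be distinguished from the sunflower conjecture of Erd\H{o}s and Rado \cite{ER}, which concerns $m$-element sets in a ground set of arbitrary size. That conjecture is stronger, and we do not prove it.

\section{Preliminaries}

Graphs and hypergraphs are finite and simple, regular subgraphs are non-empty, and logarithms are natural. The integer $k\ge3$ is fixed throughout.

\subsection{Basic notation}

Let $[m]:=\{1,\ldots,m\}$, and let $\binom{[N]}{m}$ be the family of $m$-element subsets of $[N]$. For a graph $G$, we write $e(G)$ for its number of edges, $d(G)$ for its average degree, $N_G(v)$ for the neighbourhood of a vertex $v$, and $G[U]$ for the subgraph induced on $U$. A \emph{matching} in a hypergraph is a set of pairwise disjoint edges. For a real function $f$ on a finite set, $\|f\|_2:=(\sum_x f(x)^2)^{1/2}$.

The following weak form of regularity will be enough for us.

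\begin{definition}\label{def:balanced}
A non-empty graph is \emph{$(\Delta,\eps)$-balanced} if its maximum degree is at most $\Delta$ and its average degree is at least $\Delta^{1-\eps}$.
\end{definition}

\subsection{Sunflowers of vectors}

We say that $k$ distinct vectors in $[q]^m$ form a \emph{$k$-sunflower} if, in each coordinate, their $k$ entries are either all equal or pairwise distinct. A family of sets or of vectors is \emph{sunflower-free} if it contains no $k$-sunflower. Let $s_k(q,m)$ be the largest size of a sunflower-free subset of $[q]^m$.

\begin{lemma}\label{lem:product}
For all positive integers $q,m,j$,
\[
        s_k(q,m)^j\le s_k(q,jm)
        \qquad\text{and}\qquad
        s_k(q^j,m)\le s_k(q,jm).
\]
\end{lemma}

\begin{proof}
Let $\cF\subseteq[q]^m$, and suppose that $\cF^j$ contains a $k$-sunflower. In some coordinate its entries are pairwise distinct. The projections to the factor containing that coordinate then form a $k$-sunflower in $\cF$. This proves the first inequality.

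For the second, identify $[q^j]^m$ with $[q]^{jm}$ by grouping the coordinates into blocks of length $j$. On each block, the members of a $k$-sunflower in $[q]^{jm}$ are all equal or pairwise distinct. Hence they also form a $k$-sunflower in $[q^j]^m$.
\end{proof}

\subsection{Regular subgraphs and the K\H{o}v\'ari--S\'os--Tur\'an bound}

We use three known theorems.

\begin{theorem}[Janzer--Sudakov \cite{JS}]\label{thm:JS}
For every positive integer $r$ there is $C(r)$ such that every graph with $n\ge3$ vertices and average degree at least $C(r)\log\log n$ has an $r$-regular subgraph.
\end{theorem}

\begin{theorem}[Pyber--R\"odl--Szemer\'edi \cite{PRS}]\label{thm:PRS}
There is $c>0$ such that, for every sufficiently large $n$, some $n$-vertex graph with at least $cn\log\log n$ edges has no $r$-regular subgraph for any $r\ge3$.
\end{theorem}

\begin{theorem}[K\H{o}v\'ari--S\'os--Tur\'an \cite{KST}]\label{thm:KST}
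For every integer $s\ge2$, an $n$-vertex graph with no $K_{s,s}$ subgraph has $O_s(n^{2-1/s})$ edges.
\end{theorem}

\section{An exponential saving in product sets}

This section proves the estimate on which the rest of the paper depends.

\begin{theorem}\label{thm:product}
There are an integer $q=q(k)\ge2$ and a constant $\gamma=\gamma(k)\in(0,1)$ such that, for every $m\ge1$,
\[
        s_k(q,m)\le q^{(1-\gamma)m}.
\]
\end{theorem}

For a finite set $X$ and a function $K:X^k\to\R$, define
\[
        \|K\|:=\max\sum_{z\in X^k}|K(z)|\prod_{i=1}^k|f_i(z_i)|,
\]
where the maximum is over all $f_1,\ldots,f_k:X\to\R$ with $\|f_i\|_2\le1$. This norm is monotone: if $|K|\le|K'|$ pointwise, then $\|K\|\le\|K'\|$. For $K:X^k\to\R$ and $K':Y^k\to\R$, the function $K\otimes K'$ on $(X\times Y)^k$ is given by
\[
        (K\otimes K')\big((z_1,z_1'),\ldots,(z_k,z_k')\big):=K(z)K'(z').
\]
For a permutation $\sigma\in S_k$, let $\fix(\sigma)$ be its number of fixed points, and define $\delta_\sigma:[q]^k\to\{0,1\}$ by
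\[
        \delta_\sigma(z):=\prod_{i=1}^k\one[z_i=z_{\sigma(i)}].
\]
Thus $\delta_\sigma(z)=1$ exactly when $z$ is constant on every cycle of $\sigma$. If $\sigma(i)=i$, then $\delta_\sigma(z)$ does not depend on $z_i$.

The first lemma is a form of the generalised H\"older inequality; compare \cite{Finner}.

\begin{lemma}[Norm estimates]\label{lem:norm}
We have $\|K\otimes K'\|\le\|K\|\,\|K'\|$ for all $K,K'$, and $\|\delta_\sigma\|\le q^{\fix(\sigma)/2}$ for all $\sigma\in S_k$.
\end{lemma}

\begin{proof}
Let $f_i:X\times Y\to\R$ satisfy $\|f_i\|_2\le1$, and put $g_i(x):=\|f_i(x,\cdot)\|_2$. Then $\|g_i\|_2\le1$. Summing first over $z'$ gives
\[
        \sum_{z,z'}|K(z)|\,|K'(z')|\prod_i|f_i(z_i,z_i')|
        \le\|K'\|\sum_z|K(z)|\prod_ig_i(z_i)
        \le\|K'\|\,\|K\|.
\]

Now let $f_i:[q]\to\R$ satisfy $\|f_i\|_2\le1$. Then
\[
        \sum_z\delta_\sigma(z)\prod_i|f_i(z_i)|
        =\prod_{C}\ \sum_{b\in[q]}\ \prod_{i\in C}|f_i(b)|,
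\]
where $C$ runs over the cycles of $\sigma$. By the Cauchy--Schwarz inequality, a fixed point contributes a factor of at most $\sqrt q$. A longer cycle contributes at most $1$: apply the Cauchy--Schwarz inequality to two of its functions, and use $|f_i|\le1$ for the others.
\end{proof}

Let $\cD\subseteq S_k$ be the set of derangements, that is, the permutations with no fixed point. Put
\[
        w:=|\cD|,\qquad \lambda:=w+k-1.
\]
Since $k\ge3$, we have $\lambda\ge w+2$. Let $\delta_*:[q]^k\to\{0,1\}$ be the indicator of the constant tuples, and define
\[
        T:=\lambda\delta_*+(-1)^k\sum_{\sigma\in S_k}\sgn(\sigma)\delta_\sigma,
        \qquad
        T_0:=\lambda\delta_*+(-1)^k\sum_{\sigma\in\cD}\sgn(\sigma)\delta_\sigma.
\]
The point of the next lemma is that the norm of $T_0$ is smaller than the diagonal value of $T$.

\begin{lemma}[The sunflower tensor]\label{lem:tensor}
The following statements hold.
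\begin{enumerate}[(i)]
\item If $z$ is constant, then $T(z)=\lambda$. If the entries of $z$ are neither all equal nor pairwise distinct, then $T(z)=0$.
\item $\|T_0\|\le w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum $\sum_{\sigma\in S_k}\sgn(\sigma)\delta_\sigma(z)$ is the determinant of the matrix $(\one[z_i=z_j])_{i,j}$. If two entries of $z$ are equal, then this matrix has two equal rows. This gives (i).

For (ii), let $J$ be the $k\times k$ all-ones matrix and $I$ the identity matrix. The eigenvalues of $J-I$ are $k-1$ and $-1$, the latter with multiplicity $k-1$. Hence
\[
        \sum_{\sigma\in\cD}\sgn(\sigma)=\det(J-I)=(-1)^{k-1}(k-1).
\]
For constant $z$, it follows that
\[
        T_0(z)=\lambda-(k-1)=w=\sum_{\sigma\in\cD}\delta_\sigma(z).
\]
For non-constant $z$, we have $\delta_*(z)=0$, and so $|T_0(z)|\le\sum_{\sigma\in\cD}\delta_\sigma(z)$. Thus $|T_0|\le\sum_{\sigma\in\cD}\delta_\sigma$ everywhere. By Lemma~\ref{lem:norm}, $\|T_0\|\le\sum_{\sigma\in\cD}\|\delta_\sigma\|\le w$.
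\end{proof}

We next construct the function on which the tensor will be evaluated.

\begin{lemma}[A concentrated test function]\label{lem:test}
Let $1\le h\le m$, and let $\cF\subseteq[q]^m$ satisfy
\[
        |\cF|\ge(2k+2)\binom mh q^{m-h}.
\]
Then there is a function $u:\cF\to\R$ such that
\begin{enumerate}[(i)]
\item $\|u\|_2\le1$ and $\sum_{x\in\cF}u(x)^k\ge1/2$;
\item $\sum_{x\in\cF}u(x)g(x)=0$ for every $g:[q]^m\to\R$ that depends on at most $m-h$ coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L\subseteq\R^{\cF}$ be spanned by the restrictions of the functions $g$ in (ii). Then
\[
        \dim L\le\binom mh q^{m-h}\le\frac{|\cF|}{2k+2}.
\]
Let $\Pi$ be the matrix of the orthogonal projection of $\R^{\cF}$ onto $L^\perp$. Its trace is $|\cF|-\dim L$, so some diagonal entry $p:=\Pi_{yy}$ is at least $1-1/(2k+2)$.

Let $u$ be the column of $\Pi$ indexed by $y$. Then $u\in L^\perp$, which is (ii). Since $\Pi$ is symmetric and $\Pi^2=\Pi$, we have $\|u\|_2^2=u(y)=p\le1$. In particular, $|u|\le1$ and $\sum_{x\ne y}u(x)^2=p-p^2\le1-p$. Therefore
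\[
        \sum_{x\in\cF}u(x)^k\ge p^k-(1-p)\ge1-(k+1)(1-p)\ge\frac12.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Choose a positive integer $\ell$ so large that, with $q:=6\ell$,
\begin{equation}\label{eq:ell}
        \left(\frac{w+2}{w+1}\right)^{\ell}\ge4\,(k!\sqrt q)^k.
\end{equation}
This is possible because the left-hand side is exponential in $\ell$, while the right-hand side grows polynomially.

\begin{claim}\label{claim:saving}
If $h\ge1$ is an integer and $m=\ell h$, then $s_k(q,m)<(2k+2)2^{-h}q^m$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:saving}]
Suppose that $\cF\subseteq[q]^m$ is sunflower-free and $|\cF|\ge(2k+2)2^{-h}q^m$. Since $\binom mhq^{-h}\le(e\ell/q)^h\le2^{-h}$, Lemma~\ref{lem:test} provides a function $u$. For $K:([q]^m)^k\to\R$, put
\[
        \Lambda(K):=\sum_{x^1,\ldots,x^k\in\cF}K(x^1,\ldots,x^k)\,u(x^1)\cdots u(x^k).
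\]
Then $\Lambda$ is linear and $|\Lambda(K)|\le\|K\|$. We estimate $\Lambda(T^{\otimes m})$ in two ways.

Suppose that $x^1,\ldots,x^k\in\cF$ and $T^{\otimes m}(x^1,\ldots,x^k)\ne0$. By Lemma~\ref{lem:tensor}(i), the entries in each coordinate are all equal or pairwise distinct. If the second case occurred in some coordinate, the vectors would be distinct and would form a $k$-sunflower. Hence $x^1=\cdots=x^k$, and so
\begin{equation}\label{eq:lower}
        \Lambda(T^{\otimes m})=\lambda^m\sum_{x\in\cF}u(x)^k\ge\frac{\lambda^m}{2}.
\end{equation}

For the upper bound, let $\Omega:=\{0\}\cup(S_k\setminus\cD)$, where $0$ is a formal symbol. For $\sigma\in S_k\setminus\cD$, put $T_\sigma:=(-1)^k\sgn(\sigma)\delta_\sigma$ and $a_\sigma:=1$. Put also $a_0:=w$ and $\fix(0):=0$. By the definitions and Lemmas~\ref{lem:norm} and~\ref{lem:tensor}(ii),
\[
        T=\sum_{\omega\in\Omega}T_\omega,
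        \qquad
        \|T_\omega\|\le a_\omega q^{\fix(\omega)/2}\quad(\omega\in\Omega).
\]
Expanding the tensor power gives
\[
        \Lambda(T^{\otimes m})=\sum_{\omega_1,\ldots,\omega_m\in\Omega}
        \Lambda(T_{\omega_1}\otimes\cdots\otimes T_{\omega_m}).
\]
Consider one term of this sum, and let $f:=\sum_{j}\fix(\omega_j)$.

If $f\ge kh$, then there is $i\in[k]$ such that, for at least $h$ indices $j$, the element $\omega_j$ is a permutation fixing $i$. As a function of $x^i$, with the other vectors held fixed, $T_{\omega_1}\otimes\cdots\otimes T_{\omega_m}$ then depends on at most $m-h$ coordinates. Summing over $x^i$ first and applying Lemma~\ref{lem:test}(ii) shows that the term is zero.

If $f<kh$, then $q^{f/2}\le(k!\sqrt q)^{kh}(k!)^{-f}$. By Lemma~\ref{lem:norm}, the absolute value of the term is at most
\[
        q^{f/2}\prod_{j=1}^ma_{\omega_j}
        \le(k!\sqrt q)^{kh}\prod_{j=1}^m a_{\omega_j}(k!)^{-\fix(\omega_j)}.
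\]

There are fewer than $k!$ permutations in $\Omega$, and each has a fixed point. Therefore
\[
        \sum_{\omega\in\Omega}a_\omega(k!)^{-\fix(\omega)}\le w+1.
\]
Summing over all terms and using \eqref{eq:ell}, we obtain
\[
        |\Lambda(T^{\otimes m})|\le(k!\sqrt q)^{kh}(w+1)^m
        \le4^{-h}(w+2)^m\le\frac{\lambda^m}{4}.
\]
This contradicts \eqref{eq:lower}.
\end{proof}

Now let $m\ge1$ be arbitrary. For every positive integer $j$, Lemma~\ref{lem:product} and Claim~\ref{claim:saving} with $h=jm$ give
\[
        s_k(q,m)^{\ell j}\le s_k(q,\ell jm)\le(2k+2)2^{-jm}q^{\ell jm}.
\]
Taking $(\ell j)$th roots and letting $j\to\infty$ yields $s_k(q,m)\le(2^{-1/\ell}q)^m$. The theorem follows with $\gamma:=\log2/(\ell\log q)$.
\end{proof}

\section{Sunflowers of sets and of matchings}

In this section, $q$ and $\gamma$ are the constants from Theorem~\ref{thm:product}. An averaging argument transfers that theorem to uniform set systems.

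\begin{lemma}[Transfer to set systems]\label{lem:transfer}
Let $N,m,t,Q$ be positive integers with $t\le m$ and $(Q-1)t\le N-m$. Then every sunflower-free family $\cF\subseteq\binom{[N]}m$ satisfies
\[
        |\cF|\le\frac{s_k(Q,t)}{Q^t}\binom Nm.
\]
\end{lemma}

\begin{proof}
Since $m-t+Qt\le N$, we may choose uniformly at random a set $Z\subseteq[N]$ of size $m-t$ together with distinct elements $v_{j,b}\in[N]\setminus Z$, for $j\in[t]$ and $b\in[Q]$. For $x\in[Q]^t$, put
\[
        S_x:=Z\cup\{v_{j,x_j}:j\in[t]\}.
\]
The map $x\mapsto S_x$ sends a $k$-sunflower of vectors to a $k$-sunflower of sets. Hence $S_x\in\cF$ for at most $s_k(Q,t)$ vectors $x$. On the other hand, each $S_x$ is uniformly distributed in $\binom{[N]}m$, so the expected number of such $x$ is $Q^t|\cF|/\binom Nm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sunflower}]
Let $\cF$ be a sunflower-free family of subsets of $[N]$, where $N\ge4q$, and put $t:=\lfloor N/(4q)\rfloor$. For $N/4\le m\le3N/4$, Lemma~\ref{lem:transfer} with $Q=q$ and Theorem~\ref{thm:product} show that $\cF$ has at most $q^{-\gamma t}\binom Nm$ members of size $m$. By Hoeffding's inequality, at most $2e^{-N/8}2^N$ subsets of $[N]$ have size outside this range. Therefore
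\[
        |\cF|\le\big(q^{-\gamma t}+2e^{-N/8}\big)2^N,
\]
which is at most $(2-c_k)^N$ for a suitable $c_k>0$ and all large $N$.
\end{proof}

For matchings we need the larger saving that is available when the sets are small compared with the ground set.

\begin{lemma}[Sparse set systems]\label{lem:sparse}
Let $1\le m\le N$. Then every sunflower-free family $\cF\subseteq\binom{[N]}m$ satisfies
\[
        |\cF|\le\left(\frac{qm}{N}\right)^{\gamma m}\binom Nm.
\]
\end{lemma}

\begin{proof}
Let $j$ be the largest integer with $q^jm\le N$, so that $q^{-j}<qm/N$. If $j=0$, the bound is trivial. Otherwise, apply Lemma~\ref{lem:transfer} with $Q=q^j$ and $t=m$. By Lemma~\ref{lem:product} and Theorem~\ref{thm:product},
\[
        \frac{|\cF|}{\binom Nm}\le\frac{s_k(q,jm)}{q^{jm}}\le q^{-\gamma jm}\le\left(\frac{qm}{N}\right)^{\gamma m}.\qedhere
\]
\end{proof}

\begin{lemma}[Matchings with a common vertex set]\label{lem:matchings}
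For every integer $r\ge2$, there are $\eta\in(0,1)$ and $D_0$, depending only on $k$ and $r$, such that the following holds for $D\ge D_0$. Let $\mathcal H$ be an $r$-uniform hypergraph with $n\ge1$ vertices, maximum degree at most $D$, and at least $D^{1-\eta}n$ edges. Then $\mathcal H$ has $k$ pairwise edge-disjoint non-empty matchings that cover the same vertex set.
\end{lemma}

\begin{proof}
Put $\eta:=\gamma/(4r)$. Let $N$ be the number of edges of $\mathcal H$, and let
\[
        m:=\left\lceil\frac{N}{2rD}\right\rceil.
\]
Since $N\ge D^{1/2}$, we have $m/N\le1/(2rD)+1/N\le2D^{-1/2}$.

Any $m-1$ edges meet at most $(m-1)rD<N/2$ edges in total. Choosing edges one at a time, we see that the number of matchings with $m$ edges is at least
\[
        \frac{(N/2)^m}{m!}\ge2^{-m}\binom Nm.
\]
Each of them covers $rm$ vertices, and the number of vertex sets of this size is
\[
        \binom n{rm}\le\left(\frac{en}{rm}\right)^{rm}
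        \le\left(\frac{2enD}{N}\right)^{rm}
        \le\big((2e)^rD^{\gamma/4}\big)^m.
\]
Hence there is a family $\cF$ of matchings with $m$ edges, all covering the same set $S$, such that
\[
        \frac{|\cF|}{\binom Nm}\ge\big(2(2e)^rD^{\gamma/4}\big)^{-m}
        >\big(2qD^{-1/2}\big)^{\gamma m}
        \ge\left(\frac{qm}{N}\right)^{\gamma m}.
\]
The strict inequality holds once $D_0$ is large in terms of $k$ and $r$.

View the members of $\cF$ as $m$-element subsets of the edge set. By Lemma~\ref{lem:sparse}, some $M_1,\ldots,M_k\in\cF$ form a $k$-sunflower. Let $M$ be their common intersection. The matchings $M_i\setminus M$ are pairwise edge-disjoint. They are non-empty, because the $M_i$ are distinct and have the same size. Each of them covers exactly the vertices of $S$ that are not covered by $M$.
\end{proof}

\section{Induced reductions and proof of the main theorem}

Three elementary lemmas lead from a graph with a regular subgraph to a hypergraph satisfying the assumptions of Lemma~\ref{lem:matchings}. Each passes to an induced subgraph.

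\begin{lemma}[A balanced induced subgraph]\label{lem:balanced}
Let $0<\eps<1$, and let $r$ be sufficiently large in terms of $\eps$. If $G$ has an $r$-regular subgraph, then $G$ has a $(\Delta,\eps)$-balanced induced subgraph for some $\Delta\ge r/2$.
\end{lemma}

\begin{proof}
Take $r$ so large that
\[
        \sum_{j\ge0}(2^{j-1}r)^{-\eps/2}\le\frac14
        \qquad\text{and}\qquad
        (2x)^{1+\eps/2}\le x^{1+\eps}\quad\text{for all }x\ge r/2.
\]
Let $R$ be an $r$-regular subgraph of $G$, with vertex set $V_0$. Given $V_i$, put $d_i:=d(G[V_i])$, and let $V_{i+1}$ consist of the vertices with degree at most $d_i^{1+\eps/2}$ in $G[V_i]$. Then $|V_i\setminus V_{i+1}|\le d_i^{-\eps/2}|V_0|$. We stop at the first $i$ for which $d_{i+1}\ge d_i/2$.

We check by induction that all the average degrees that occur are at least $r/2$. Clearly $d_0\ge r$. Suppose that $d_i\ge r/2$ and that the process has not stopped at an earlier index. Then $d_{i-j}\ge2^{j-1}r$ for $0\le j\le i$, and so $|V_0\setminus V_{i+1}|\le|V_0|/4$. Thus $R$ has at least $r|V_0|/2-r|V_0|/4$ edges inside $V_{i+1}$, which gives $d_{i+1}\ge r/2$.

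In particular, the process stops at some $i$. The graph $G[V_{i+1}]$ has average degree $d:=d_{i+1}\ge r/2$ and maximum degree at most $(2d)^{1+\eps/2}\le d^{1+\eps}$. It is therefore $(\Delta,\eps)$-balanced with $\Delta:=d^{1+\eps}$.
\end{proof}

\begin{lemma}[Removing short cycles]\label{lem:girth}
Let $s\ge2$ be an integer, let $0<\eps\le1/(10s)$, and let $\Delta$ be sufficiently large in terms of $s$ and $\eps$. Then every $(\Delta,\eps)$-balanced graph $G$ with no $K_{s,s}$ subgraph has an induced subgraph of girth at least five that is $(11\Delta^{1/(5s)},10s\eps)$-balanced.
\end{lemma}

\begin{proof}
Let $G$ have $n$ vertices, and put $\rho:=1/(5s)$ and $p:=\Delta^{\rho-1}$. By Theorem~\ref{thm:KST}, any set of at most $2\Delta$ vertices spans at most $C\Delta^{2-5\rho}$ edges, where $C$ depends only on $s$. Hence each vertex $v$ lies in at most $C\Delta^{2-5\rho}$ triangles. A $4$-cycle $vuxy$ is determined by $u\in N_G(v)$ and an oriented edge $xy$ inside $N_G(u)\cup N_G(v)$. So $v$ lies in at most $2C\Delta^{3-5\rho}$ cycles of length four.

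Form a set $W$ by including each vertex independently with probability $p$. Let $W_1$ be the set of vertices with degree at most $11p\Delta$ in $G[W]$. Let $W_2$ be the set of vertices that lie on a cycle of length three or four in $G[W]$. Then $H:=G[W_1\setminus W_2]$ has girth at least five and maximum degree at most $11\Delta^\rho$.

Fix an edge $uv$ of $G$ and condition on $u,v\in W$. By Markov's inequality, each of $u$ and $v$ has more than $10p\Delta$ further neighbours in $W$ with probability at most $1/10$. Since $p\Delta\ge1$, it follows that
\[
        \E\,e(G[W_1])\ge\frac45p^2e(G)\ge\frac25p^2n\Delta^{1-\eps}.
\]
Also
\[
        \E|W_2|\le pn\big(Cp^2\Delta^{2-5\rho}+2Cp^3\Delta^{3-5\rho}\big)\le3Cpn\Delta^{-2\rho}.
\]
Each vertex of $W_2$ lies in at most $11p\Delta$ edges of $G[W_1]$. As $\eps<2\rho$ and $\Delta$ is large,
\[
        \E\,e(H)\ge\frac25p^2n\Delta^{1-\eps}-33Cp^2n\Delta^{1-2\rho}
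        >\frac14\Delta^{\rho-\eps}\,\E|W|.
\]
Choose an outcome with $e(H)>\frac14\Delta^{\rho-\eps}|W|$. Then $H$ is non-empty and
\[
        d(H)\ge\frac12\Delta^{\rho-\eps}\ge11\Delta^{\rho-2\eps}\ge(11\Delta^\rho)^{1-10s\eps},
\]
again because $\Delta$ is large.
\end{proof}

\begin{lemma}[An induced incidence graph]\label{lem:incidence}
Let $0<\eps\le1/2$, let $\Delta$ be sufficiently large in terms of $k$ and $\eps$, and put
\[
        D:=2k(10\Delta)^{1/k}.
\]
Then every $(\Delta,\eps)$-balanced graph $G$ of girth at least five has disjoint non-empty independent sets $A$ and $B$ such that
\begin{enumerate}[(i)]
\item every vertex of $A$ has exactly $k$ neighbours in $B$;
\item every vertex of $B$ has at most $D$ neighbours in $A$;
\item $|A|\ge D^{1-2k^2\eps}|B|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ have $n$ vertices, and put $\beta:=(10\Delta)^{-1/k}$ and $p:=\beta/\Delta$. Thus $D=2k/\beta$. Form a set $B_0$ by including each vertex independently with probability $p$. Call a vertex \emph{rich} if it has at least $k$ neighbours in $B_0$.

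A \emph{star} is a pair $(a,S)$ with $S\subseteq N_G(a)$ and $|S|=k$. We call it \emph{clean} if $S\subseteq B_0$ and the following conditions hold:
\begin{enumerate}[(a)]
\item $a$ has no neighbour in $B_0\setminus S$;
\item no vertex of $S$ has a neighbour in $B_0$;
\item no neighbour of $a$ is rich;
\item every vertex of $S$ has at most $k/\beta$ rich neighbours other than $a$.
\end{enumerate}

Fix a star and condition on $S\subseteq B_0$. Condition (a) fails with probability at most $\beta$. Since $G$ is triangle-free, $S$ is independent, so (b) fails with probability at most $k\beta$. For the same reason, a neighbour of $a$ has no neighbour in $S$. It is therefore rich with probability at most $(p\Delta)^k=\beta^k$, and (c) fails with probability at most $\Delta\beta^k=1/10$.

For (d), fix $b\in S$. Since $G$ has no $4$-cycle, a neighbour $a'\ne a$ of $b$ has no other neighbour in $S$. Hence $a'$ is rich with probability at most $\beta^{k-1}$, and the expected number of such rich neighbours is at most $\Delta\beta^{k-1}=1/(10\beta)$. By Markov's inequality and a union bound over $S$, condition (d) fails with probability at most $1/10$. Since $\beta$ is small, we conclude that each star is clean with unconditional probability at least $p^k/2$.

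Let $A$ be the set of centres $a$ of clean stars, and let $B\subseteq B_0$ be the union of their sets $S$. Condition (b) shows that $B$ is independent and that $A\cap B_0=\varnothing$. Every vertex of $A$ is rich, so (c) shows that $A$ is independent. Property (i) follows from (a). Property (ii) follows from (d), as $1+k/\beta\le D$.

By convexity, $G$ has at least $n(\Delta^{1-\eps}/k)^k$ stars. By (a), each vertex is the centre of at most one clean star. Since $\E|B_0|=\beta n/\Delta$, we get
\[
        \E|A|\ge\frac{p^kn}{2}\left(\frac{\Delta^{1-\eps}}{k}\right)^k
        =\frac{n\Delta^{-k\eps}}{20k^k\Delta}
        =\frac{D\Delta^{-k\eps}}{40k^{k+1}}\,\E|B_0|
        >D^{1-2k^2\eps}\,\E|B_0|.
\]
In the last step we used $D^{2k^2\eps}\ge\Delta^{2k\eps}$ and the fact that $\Delta$ is large. Choose an outcome with $|A|>D^{1-2k^2\eps}|B_0|$. Then $A$ and $B$ are non-empty, and (iii) holds.
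\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
By Ramsey's theorem, there is $s=s(k)\ge2$ such that every $s$-vertex graph contains $K_{k+1}$ or an independent set of size $k$. Let $\eta$ and $D_0$ be given by Lemma~\ref{lem:matchings} for $k$-uniform hypergraphs, and put
\[
        \eps:=\frac{\eta}{20k^2s}.
\]
Let $G$ have an $r$-regular subgraph, where $r$ is sufficiently large in terms of $k$.

A copy of $K_{k+1}$ is an induced $k$-regular subgraph, so we may assume that $G$ has none. If $G$ has a $K_{s,s}$ subgraph, then each side of it contains an independent set of size $k$, and these two sets induce $K_{k,k}$. So we may also assume that $G$ has no $K_{s,s}$ subgraph.

By Lemma~\ref{lem:balanced}, $G$ has a $(\Delta,\eps)$-balanced induced subgraph with $\Delta\ge r/2$. Lemma~\ref{lem:girth} then gives an induced subgraph $H$ of girth at least five that is $(\Delta',\eta/(2k^2))$-balanced, where $\Delta':=11\Delta^{1/(5s)}$. Apply Lemma~\ref{lem:incidence} to $H$, obtaining independent sets $A,B$ and the parameter $D=2k(10\Delta')^{1/k}$. Both $\Delta'$ and $D$ tend to infinity with $r$. Thus the lemmas apply, and we may assume that $D\ge D_0$.

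Let $\mathcal H$ be the hypergraph on $B$ whose edges are the sets $N_H(a)\cap B$ for $a\in A$. These sets are distinct, because $H$ has no $4$-cycle. The hypergraph $\mathcal H$ is $k$-uniform, has maximum degree at most $D$, and has at least $D^{1-\eta}|B|$ edges. By Lemma~\ref{lem:matchings}, it has $k$ pairwise edge-disjoint non-empty matchings covering the same set $B'\subseteq B$. Let $A'\subseteq A$ be the set of vertices corresponding to the edges of these matchings.

We claim that $G[A'\cup B']$ is $k$-regular. Since $H$ is induced in $G$, both $A'$ and $B'$ are independent in $G$. Every vertex of $A'$ has exactly $k$ neighbours in $B$, and all of them lie in $B'$. Every vertex of $B'$ lies in exactly one edge of each of the $k$ matchings, and so it has exactly $k$ neighbours in $A'$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound follows from Theorem~\ref{thm:PRS}. For the upper bound, let $r_k$ be an integer as in Theorem~\ref{thm:regular}. By Theorem~\ref{thm:JS}, every $n$-vertex graph with at least $\frac12C(r_k)\,n\log\log n$ edges has an $r_k$-regular subgraph. By Theorem~\ref{thm:regular}, it has an induced $k$-regular subgraph. Hence $F_k(n)\le C(r_k)\,n\log\log n$ for all sufficiently large $n$.
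\end{proof}

\begin{thebibliography}{99}

\bibitem{AGH}
J.~Ai, G.~Gutin and Y.~Hao,
A linear bound for nested cycles without geometric crossings,
arXiv:2609.02234, 2026.

\bibitem{AFK}
N.~Alon, S.~Friedland and G.~Kalai,
Regular subgraphs of almost regular graphs,
\emph{J. Combin. Theory Ser. B} 37 (1984), 79--91.

\bibitem{ASU}
N.~Alon, A.~Shpilka and C.~Umans,
On sunflowers and matrix multiplication,
\emph{Comput. Complexity} 22 (2013), 219--243.

\bibitem{ALWZ}
R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang,
Improved bounds for the sunflower lemma,
\emph{Ann. of Math.} 194 (2021), 795--815.

\bibitem{CLP}
E.~Croot, V.~F. Lev and P.~P. Pach,
Progression-free sets in $\mathbb Z_4^n$ are exponentially small,
\emph{Ann. of Math.} 185 (2017), 331--337.

\bibitem{Draganic}
N.~Dragani\'c,
New tools for sparse graph embeddings: Hybrid expanders and application to nested cycles,
arXiv:2610.16572, 2026.

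\bibitem{DGHMS}
X.~Du, A.~Gir\~ao, Z.~Hunter, R.~McCarty and A.~Scott,
Induced $C_4$-free subgraphs with large average degree,
\emph{J. Combin. Theory Ser. B} 173 (2025), 305--328.

\bibitem{EG}
J.~S. Ellenberg and D.~Gijswijt,
On large subsets of $\mathbb F_q^n$ with no three-term arithmetic progression,
\emph{Ann. of Math.} 185 (2017), 339--343.

\bibitem{ErdosAberdeen}
P.~Erd\H{o}s,
Problems and results in graph theory and combinatorial analysis,
in \emph{Proceedings of the Fifth British Combinatorial Conference} (Aberdeen, 1975), 169--192.

\bibitem{Erdos1975}
P.~Erd\H{o}s,
Some recent progress on extremal problems in graph theory,
\emph{Congr. Numer.} 14 (1975), 3--14.

\bibitem{ER}
P.~Erd\H{o}s and R.~Rado,
Intersection theorems for systems of sets,
\emph{J. London Math. Soc.} 35 (1960), 85--90.

\bibitem{ES}
P.~Erd\H{o}s and E.~Szemer\'edi,
Combinatorial properties of systems of sets,
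\emph{J. Combin. Theory Ser. A} 24 (1978), 308--313.

\bibitem{Finner}
H.~Finner,
A generalization of H\"older's inequality and some probability inequalities,
\emph{Ann. Probab.} 20 (1992), 1893--1901.

\bibitem{GKKL}
I.~Gil Fern\'andez, J.~Kim, Y.~Kim and H.~Liu,
Nested cycles with no geometric crossings,
\emph{Proc. Amer. Math. Soc. Ser. B} 9 (2022), 22--32.

\bibitem{JS}
O.~Janzer and B.~Sudakov,
Resolution of the Erd\H{o}s--Sauer problem on regular subgraphs,
\emph{Forum Math. Pi} 11 (2023), e19.

\bibitem{JST}
O.~Janzer, B.~Sudakov and I.~Tomon,
Regular subgraphs of linear hypergraphs,
\emph{Int. Math. Res. Not.}, 2024.

\bibitem{KST}
T.~K\H{o}v\'ari, V.~T. S\'os and P.~Tur\'an,
On a problem of K.~Zarankiewicz,
\emph{Colloq. Math.} 3 (1954), 50--57.

\bibitem{KLST}
M.~Kwan, S.~Letzter, B.~Sudakov and T.~Tran,
Dense induced bipartite subgraphs in triangle-free graphs,
\emph{Combinatorica} 40 (2020), 283--305.

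\bibitem{Naslund}
E.~Naslund,
The partition rank of a tensor and $k$-right corners in $\mathbb F_q^n$,
\emph{J. Combin. Theory Ser. A} 174 (2020), 105190.

\bibitem{NS}
E.~Naslund and W.~Sawin,
Upper bounds for sunflower-free sets,
\emph{Forum Math. Sigma} 5 (2017), e15.

\bibitem{Pyber}
L.~Pyber,
Regular subgraphs of dense graphs,
\emph{Combinatorica} 5 (1985), 347--349.

\bibitem{PRS}
L.~Pyber, V.~R\"odl and E.~Szemer\'edi,
Dense graphs without $3$-regular subgraphs,
\emph{J. Combin. Theory Ser. B} 63 (1995), 41--54.

\bibitem{XZZ}
Y.~Xu, J.~Zeng and X.-D. Zhang,
Polylogarithmic bounds for nested cycles without geometric crossings,
arXiv:2605.22232, 2026.

\end{thebibliography}

\end{document}
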